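# The critical line of the Ruelle zeta function for almost every negatively curved metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We make an arbitrarily small random conformal change of a negatively curved metric on a closed manifold. Almost surely, the Ruelle zeta function then has finitely many zeros and poles in $\operatorname{Re}s>\sigma$ when $\sigma$ exceeds half the topological entropy, and infinitely many zeros there when $\sigma$ is smaller. The prime geodesic theorem holds with the optimal square root remainder. The proof combines the microlocal parametrix of Dyatlov–Zworski with moment estimates for sums over geodesics.

---

This paper proves an asymptotic Riemann hypothesis for typical metrics of negative curvature. Let $M$ be a closed connected oriented manifold of dimension $n\ge2$. For a negatively curved $C^\infty$ metric on $M$, let $h$ be the topological entropy of the geodesic flow, and let $\pi(T)$ count the oriented primitive closed geodesics of length at most $T$. The product over all oriented primitive closed geodesics,
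$$\zeta(s)=\prod_\gamma(1-e^{-s\ell_\gamma}),$$
continues meromorphically to $\mathbb C$ [GLP, DZ]. We write $m(s)$ for its order at $s$, which is negative at poles.

**Theorem.** *Let $g_0$ be any negatively curved $C^\infty$ metric on $M$, and let $g_\theta$ be the random metric (1.2) below. Almost surely the following statements hold for $g_\theta$.*

1. *For every $\sigma>h/2$, $\zeta$ has finitely many zeros and poles in $\operatorname{Re}s>\sigma$.*
2. *For every $\sigma<h/2$, $\zeta$ has infinitely many zeros in $\operatorname{Re}s>\sigma$.*
3. *For every $\sigma>h/2$,*
$$\pi(T)=\sum_{\operatorname{Re}s>\sigma}m(s)\int_1^T\frac{e^{st}}t\,dt+O(e^{\sigma T}).\tag{1.1}$$

To define $g_\theta$, let $d_0$ be the distance of $g_0$, and let $\{x_{kj}\}_j$ be a maximal $2^{-k}$-separated subset of $M$. Fix $b\in C^\infty(\mathbb R;[0,1])$ equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. Let $\theta_{kj}$ be independent random variables with a common density in $C_c^\infty((-1,1))$, and put
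$$g_\theta=e^{2f_\theta}g_0,\qquad f_\theta=\sum_{k\ge k_0}2^{-k^2}\sum_j\theta_{kj}b_{kj},\qquad b_{kj}=b\big(2^kd_0(\cdot,x_{kj})\big).\tag{1.2}$$
For $|\theta_{kj}|\le1$ these metrics form a compact subset of $C^\infty$, which shrinks to $g_0$ as $k_0\to\infty$. We fix any $k_0$ so large that they are all smooth and negatively curved. In particular, the conclusions hold for a $C^\infty$-dense set of negatively curved metrics.

The leading term of (1.1) comes from $s=h$ and is due to Margulis [Mar]. Using the work of Dolgopyat [Do], Pollicott–Sharp [PS] obtained a remainder $O(e^{cT})$ with some $c<h$ for surfaces. This was extended to higher dimensions in [GLP] under a pinching condition, and by Stoyanov [St] in general. For compact hyperbolic surfaces $h=1$, and the Selberg trace formula gives the exponent $3/4$ [Ra]. The expected exponent is $1/2+\varepsilon$; see [Iw, SY] for progress on the modular surface. To our knowledge, (1.1) was not known for any closed negatively curved manifold.

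Parts 1 and 2 identify the essential spectral gap. For generic hyperbolic systems, its edge is conjectured to be half the pressure of twice the potential; see Dolgopyat–Pollicott [DP] and Faure–Weich [FW]. Jakobson–Naud [JN] made the corresponding conjecture for convex cocompact surfaces. The theorem confirms this prediction for geodesic flows with zero potential. The closest earlier results are those of Tsujii [Ts], on explicit remainders for generic expanding semiflows, and of Faure–Tsujii [FT1, FT2]. The latter find a critical line for the semiclassical zeta function, in which orbits carry different weights, and confine resonances to bands determined by extremal expansion rates.

We now describe the proof. At frequency $\omega$, the variables $\theta_{kj}$ with $k$ of order $\sqrt{\log|\omega|}$ randomize the phases $e^{-i\omega\ell}$. Two geodesics have correlated phases only if each stays close to the other. This gives square root cancellation for lengths up to $K\log|\omega|$, for every fixed $K$.

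Such cancellation over closed geodesics does not by itself exclude zeros, since many resonances could cancel in a trace. We therefore estimate the resolvent $R(s)$ of the flow. The main idea of [DZ] is to add a smoothing absorbing operator $W$, whose resolvent $R_\hbar$ has no poles and has a known wave front set, and to write
$$R=R_\hbar+R_\hbar WR_\hbar+R_\hbar WRWR_\hbar.\tag{1.3}$$
This reduces the norm of $R^N$ on an anisotropic space to matrix elements between smooth forms, which are sums over geodesic arcs. The reduction loses a power of $|\omega|$ that is independent of $K$. Taking $N$ of order $K\log|\omega|$ and extracting the $N$-th root makes the loss as small as we wish.

**Remarks.** (i) The theorem makes no assertion about a prescribed metric, such as a hyperbolic one. The number of terms in (1.1) may grow as $\sigma\downarrow h/2$.

(ii) No formula of the form (1.1), with a finite sum, can hold with $0<\sigma<h/2$. Otherwise $P(s)=\sum_{\gamma\text{ primitive}}\ell_\gamma e^{-s\ell_\gamma}$ would have finitely many poles in $\operatorname{Re}s>\sigma$. So would $\zeta'/\zeta=\sum_{j\ge1}P(js)$, contrary to part 2.

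(iii) Several techniques are borrowed. High powers of the resolvent were used by Liverani [Li]. The diagonal approximation is the heuristic behind the conjecture in [FW], and Gossart [Go] studied flat traces for random roof functions. Perturbations of the metric are used to separate lengths in [DJ, DK]. Positivity of a mean square is used to produce resonances in [JN].

**Organization of the paper.** Section 2 collects geometric and microlocal facts. Section 3 contains the probabilistic estimates, and §4 proves the theorem. Appendix A proves the two geometric lemmas, and Appendix B proves a polynomial bound for $\zeta'/\zeta$.

**Notation.** The letter $C$ denotes constants that may change from line to line. Implied constants and the rate of convergence in $o(1)$ may depend on the parameters $K$ and $A$ introduced below. The numbered constants $C_0,C_1,\dots$ do not.

## 2. Preliminaries

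### 2.1. Geodesics

Fix $\kappa>0$ such that every $g_\theta$ has curvature at most $-\kappa^2$ and entropy $h>2\kappa$. We regard all the geodesic flows as flows $\varphi_t=e^{tV}$ on the single manifold $X=(TM\setminus0)/\mathbb R_+$.

For large $k$ put
$$\rho=2^{-k},\qquad a=2^{-k^2},\qquad\Omega=a^{-2},\qquad I_k=\{\omega\in\mathbb R:\Omega^{9/10}\le|\omega|\le\Omega\}.$$
The sets $I_k$ cover all large frequencies. We consider times $3\le T\le Kk^2$, where $K$ is a fixed integer. As $k\to\infty$,
$$\rho^{-1}=\Omega^{o(1)},\quad T=\Omega^{o(1)},\quad e^T=\Omega^{O(1)},\quad|\omega|a\ge\Omega^{2/5}\ \text{ on }I_k.\tag{2.1}$$

Let $\bar g$ be obtained from $g_\theta$ by setting $\theta_{kj}=0$ for this $k$ and all $j$. Bars denote objects associated with $\bar g$. We write $\mathbb E_k$ for expectation in the variables $(\theta_{kj})_j$ alone. All estimates for $\mathbb E_k$ will be uniform in the remaining variables. The two metrics differ by a factor $1+O(a)$, so $h=\bar h+O(a)$ and $e^{hT}\sim e^{\bar hT}$.

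A *class* $c$ is either a nontrivial free homotopy class of loops or a homotopy class of paths from $x$ to $y$. It contains exactly one geodesic of $g_\theta$, also denoted by $c$, of length $\ell_c$. For an arc, let $\Phi_-,\Phi_+\in X$ be its initial and final directions, viewed locally as functions of $(x,y)$.

Let $\mathcal C_T$ and $\mathcal C_T(x,y)$ be the sets of classes of the two kinds with $|\bar\ell_c-T|\le2$. They have $\Omega^{O(1)}$ elements, and they contain all classes with $|\ell_c-T|\le1$.

**Lemma 2.1.** *Let $\partial=\partial/\partial\theta_{kj}$. The following hold uniformly in $\theta$, $j$, and $c\in\mathcal C_T\cup\mathcal C_T(x,y)$.*

1. *The geodesic $c$ can be parametrized by $[0,\bar\ell_c]$ so that suitable lifts of $c(t)$ and $\bar c(t)$ are at distance $o(\rho)$.*
2. *We have $\partial\ell_c=a\int_cb_{kj}\,ds$, and $|\partial^N\ell_c|\le a\Omega^{o(1)}$ for each $N\ge1$.*
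3. *For arcs, $\Phi_\pm$, $d_{x,y}\Phi_\pm$ and $d_{x,y}\ell_c$ are bounded together with each of their $\partial$-derivatives. Moreover, $|d_y\Phi_-|+|d_x\Phi_+|\le Ce^{-\kappa T}$.*

The *ends* of an arc $\bar c$ are its initial and final subarcs of length $\min(\Lambda,\bar\ell_c)$, where
$$\Lambda=3\kappa^{-1}\log\Omega.$$
A tuple $(c_1,\dots,c_p)$ of closed classes is *linked* if each $\bar c_i$ lies within $d_0$-distance $6\rho$ of $\bigcup_{l\ne i}\bar c_l$. For arcs we use the same definition, with the ends of $\bar c_i$ added to this union. Being linked does not depend on the variables of scale $k$.

**Lemma 2.2.** *For $p=2,4$, the number of linked $p$-tuples in $\mathcal C_T$ is at most $e^{p\bar hT/2}\Omega^{o(1)}$. The number of linked pairs in $\mathcal C_T(x,y)$ is at most $e^{\bar hT}\Omega^{C_1+o(1)}$.*

Both lemmas are proved in Appendix A.

### 2.2. Trace and correlation identities

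Fix a Riemannian metric on $X$, independent of $\theta$, with Hodge Laplacian $\Delta\ge0$. On differential forms put
$$U_t=\varphi_{-t}^*,\qquad R(s)=(\mathcal L_V+s)^{-1}=\int_0^\infty e^{-st}U_t\,dt\quad(\operatorname{Re}s\gg1).\tag{2.2}$$
Choose $C_0$ such that $h\le C_0$ and $\|U_t\|_{L^2\to L^2}\le Ce^{C_0t}$ for all $\theta$ and $t\ge0$. The poles of the continuation of $R$ on $q$-forms are called *resonances in degree $q$*.

Let $t_0>0$ be smaller than every period, and let $\mathcal E_0^q$ be the bundle of $q$-forms annihilated by $\iota_V$. By [DZ, §§2.2 and 4], the flat traces
$$f_q(s)=e^{-t_0s}\operatorname{tr}^\flat\big(U_{t_0}R(s)|_{\mathcal E_0^q}\big)$$
are meromorphic. They have simple poles with positive integer residues at the poles of $R|_{\mathcal E_0^q}$, and
$$\frac{\zeta'}\zeta(s)=\sum_\gamma\ell_\gamma^\sharp e^{-s\ell_\gamma}=\sum_q(-1)^{q+n-1}f_q(s).\tag{2.3}$$
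The series runs over all closed geodesics and converges for $\operatorname{Re}s>h$. Here $\ell^\sharp_\gamma$ is the primitive length.

If $\alpha$ is the invariant contact form, the bundle of all $q$-forms splits as $\mathcal E_0^q\oplus\alpha\wedge\mathcal E_0^{q-1}$. The corresponding flat trace is therefore $F_q=f_q+f_{q-1}$, and
$$\zeta'/\zeta=\sum_q(-1)^{q+n}qF_q.\tag{2.4}$$
Every zero or pole of $\zeta$ is a resonance. By (2.3), a pole of $\zeta$ comes from some $\mathcal E_0^q$ with $q\ne n-1$. Wedging with $\alpha$ when $q\ge n$, we see that
$$\text{every pole of $\zeta$ is a resonance in a degree other than $n-1$ and $n$.}\tag{2.5}$$

Next we express correlations as sums over arcs. By the Cartan–Hadamard theorem, $X\times(0,\infty)$ is diffeomorphic to $(\widetilde M\times\widetilde M\setminus\mathrm{diag})/\pi_1(M)$. Let $u,v$ be forms of degrees $q$ and $2n-1-q$, and let $\chi\in C_c^\infty((0,\infty))$. Changing variables in the integral of $\chi(t)\,dt\wedge u\wedge\varphi_t^*v$ gives
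$$\int\chi(t)\int_XU_tu\wedge v\,dt=\int_{M\times M}\sum_{c:\,x\to y}\chi(\ell_c)J_c\,dx\,dy,\tag{2.6}$$
where $dx\,dy$ is the volume of $g_0\times g_0$ and
$$J_c\,dx\,dy=\pm\,d\ell_c\wedge\Phi_-^*u\wedge\Phi_+^*v.$$

If $d_y\Phi_-$ and $d_x\Phi_+$ are replaced by zero, this form vanishes unless $q\in\{n-1,n\}$. Lemma 2.1 thus gives, for $c\in\mathcal C_T(x,y)$,
$$|J_c|\le C\|u\|_\infty\|v\|_\infty e^{(\beta_q-h/2)T},\qquad
\beta_q=\begin{cases}h/2,&q\in\{n-1,n\},\\ h/2-\kappa,&\text{otherwise.}\end{cases}\tag{2.7}$$
Note that $\beta_q>0$.

### 2.3. The microlocal parametrix

In this subsection the metric is fixed, and no uniformity in $\theta$ is needed. Let $\tilde\varphi_t$ be the symplectic lift of the flow to $T^*X$. Set
$$\Gamma=\{(z,z):z\in T^*X\}\cup\{(\tilde\varphi_tz,z):t\ge0,\ z=(x,\xi),\ \xi(V)=0\}.$$
The next statement is taken from [DZ, §3, Propositions 3.1, 3.2 and 3.4]. The spectral parameter there is $\lambda=is$.

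**Proposition 2.3.** *There are $r>0$ and a Hilbert space $\mathcal H$ of currents, graded by degree, with a family of equivalent norms $\|\cdot\|_\hbar$, such that the following hold.*

1. *Smooth forms are dense in $\mathcal H$, and $\Psi^0(X)$ acts continuously on $\mathcal H$. The inclusions $H^r\subset\mathcal H\subset H^{-r}$ have norms $O(\hbar^{-r})$.*
2. *The resolvent $R(s):\mathcal H\to\mathcal H$ is meromorphic in $\operatorname{Re}s>-1$. For large $\operatorname{Re}s$ it is holomorphic and given by (2.2), and it is uniformly bounded on $H^{-r}$.*
3. *For each small $\delta>0$ there is a degree-preserving $Q_\hbar\in\Psi_\hbar^0$, with $\operatorname{WF}_\hbar(Q_\hbar)\subset\{|\xi|<\delta\}$, with the following property. Put $W_\hbar=\hbar^{-1}Q_\hbar$. For small $\hbar$, uniformly in $-1\le\operatorname{Re}s\le\hbar^{-1}$ and $|\operatorname{Im}s|\le\hbar^{-2/3}$, the inverse $R_\hbar(s)=(\mathcal L_V+s+W_\hbar)^{-1}$ exists and satisfies*
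$$\|R_\hbar(s)\|_\hbar\le C,\qquad\operatorname{WF}'_\hbar(R_\hbar(s))\cap T^*(X\times X)\subset\Gamma.\tag{2.8}$$

Since $Q_\hbar$ is compactly microlocalized, we also have
$$\|W_\hbar\|_{H^{-N}\to H^{N'}}=O(\hbar^{-N-N'-1}),\qquad N,N'\ge0.\tag{2.9}$$

The wave front set bound in (2.8) has the following consequence. It is a version for forms of estimates of Jin–Zworski [JZ] and Jin–Tao [JT], and is proved in Appendix B.

**Proposition 2.4.** *Suppose that $\zeta$ has finitely many zeros and poles in $\operatorname{Re}s>\sigma$, where $\sigma>0$. For each $\sigma'>\sigma$ there is $C$ such that $|\zeta'/\zeta(s)|\le|\operatorname{Im}s|^C$ when $\operatorname{Re}s\ge\sigma'$ and $|\operatorname{Im}s|\ge C$.*

## 3. Cancellation in sums over geodesics

### 3.1. Unlinked tuples

**Lemma 3.1.** *Let $(c_1,\dots,c_p)$, $p\le4$, be an unlinked tuple in $\mathcal C_T$ or $\mathcal C_T(x,y)$. There are $i$ and $j$ such that the following hold for all values of the variables of scale $k$, with $\partial=\partial/\partial\theta_{kj}$.*

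1. *We have $\partial\ell_{c_i}\ge a\rho/C$. The other geodesics do not depend on $\theta_{kj}$. For arcs, this remains true when their endpoints are moved slightly.*
2. *For arcs, the directions of $c_i$ satisfy $\partial^N\Phi_\pm=O(\Omega^{-2})$ for each $N\ge1$.*
3. *If $\omega_1,\dots,\omega_p\in I_k$ and $|\partial^NG|\le\Omega^{o(1)}$ for each $N\ge0$, then*
$$\mathbb E_k\big[G\,e^{-i\sum_l\omega_l\ell_{c_l}}\big]=O(\Omega^{-\infty}).$$

*Proof.* Some point $z$ of some $\bar c_i$ is at distance more than $6\rho$ from the other $\bar c_l$ and, for arcs, from the ends of $\bar c_i$. Choose $x_{kj}$ within $\rho$ of $z$. Then $b_{kj}=1$ on $B(z,\rho)$, and $b_{kj}$ vanishes outside $B(z,4\rho)$.

By Lemma 2.1, the geodesics $c_l$, $l\ne i$, stay away from the support of $b_{kj}$. They therefore remain geodesics when $\theta_{kj}$ varies. The curve $c_i$ has length at least $\rho/C$ inside $B(z,\rho)$. This proves part 1.

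For part 2, take two values of $\theta_{kj}$. The initial portions $0\le t\le\Lambda$ of the two corresponding curves $c_i$ avoid the support of $b_{kj}$, so they are geodesics of one and the same metric. Their lifts start at the same point, have lengths at least $\Lambda-1$, and end at distance at most $1$. By comparison with curvature $-\kappa^2$, the angle between them is $O(e^{-\kappa\Lambda})=O(\Omega^{-3})$.

Thus $\Phi_-$, as a function of $\theta_{kj}\in[-1,1]$, has oscillation $O(\Omega^{-3})$. Its $C^{3N}$ norm is bounded by Lemma 2.1. Interpolation gives $\partial^N\Phi_-=O(\Omega^{-2})$, and the same argument applies to $\Phi_+$.

For part 3, integrate by parts in $\theta_{kj}$. There are no boundary terms, because the density is smooth and compactly supported. The function $\ell_{c_i}/a$ has first derivative at least $\rho/C$, and each of its derivatives is at most $\Omega^{o(1)}$. By (2.1), every integration by parts gains a factor $\Omega^{-2/5+o(1)}$. ∎

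### 3.2. Closed geodesics

Fix $0\le\psi\in C_c^\infty((-1,1))$, positive on $[-\frac12,\frac12]$, with $\sum_{T\in\mathbb Z}\psi(t-T)=1$. Put
$$S(\omega,T)=\sum_\gamma\ell^\sharp_\gamma\,\psi(\ell_\gamma-T)e^{-i\omega\ell_\gamma}.$$

**Proposition 3.2.** *Almost surely, for every integer $K\ge1$, every $\varepsilon>0$, and all sufficiently large $k$,*
$$\int_{I_k}|S(\omega,T)|\frac{d\omega}{|\omega|}\le\Omega^\varepsilon e^{hT/2}\quad\text{for all integers }3\le T\le Kk^2,\tag{3.1}$$
$$\sup_{\omega\in I_k}|S(\omega,T)|\ge e^{hT/2}\quad\text{for }T=Kk^2.\tag{3.2}$$

*Proof.* Expand $|S|^2=S_{\rm l}+S_{\rm u}$ into its sums over linked and unlinked pairs in $\mathcal C_T$. Each weight $\ell^\sharp_\gamma\psi(\ell_\gamma-T)$ is at most $\Omega^{o(1)}$, as is each of its $\partial$-derivatives. Lemmas 2.2 and 3.1 give
$$|S_{\rm l}|\le e^{\bar hT}\Omega^{o(1)}\quad(\omega\in\mathbb R),\qquad\mathbb E_kS_{\rm u}=O(\Omega^{-\infty})\quad(\omega\in I_k).\tag{3.3}$$
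Hence $\mathbb E_k$ of the integral in (3.1) is at most $e^{\bar hT/2}\Omega^{o(1)}$. By Markov's inequality, (3.1) fails for some $T$ with probability at most $\Omega^{-\varepsilon+o(1)}$. This is summable in $k$, so the Borel–Cantelli lemma applies. Only countably many $K$ and $\varepsilon$ need to be considered.

For (3.2), let $\chi(\omega)=(1-|\omega|/\Omega)_+$. Its Fourier transform is nonnegative, so every linked pair contributes a nonnegative amount to $\int_{\mathbb R}\chi S_{\rm l}\,d\omega$. Keep only the pairs $(\gamma,\gamma)$, and use Margulis's theorem $\pi(T)\sim e^{hT}/hT$. This gives
$$\int_{\mathbb R}\chi S_{\rm l}\,d\omega\ge c_\theta\,\Omega Te^{hT},\qquad c_\theta>0.\tag{3.4}$$
By (3.3), restricting the integral to $I_k$ changes it by at most $\Omega^{9/10+o(1)}e^{hT}$.

It remains to bound $Y=\int_{I_k}\chi S_{\rm u}\,d\omega$. Expand $\mathbb E_k|Y|^2$ as a sum over quadruples $(\gamma_1,\dots,\gamma_4)$ in which the pairs $(\gamma_1,\gamma_2)$ and $(\gamma_3,\gamma_4)$ are unlinked. By Lemma 3.1, the unlinked quadruples contribute $O(\Omega^{-\infty})$ in total.

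For a linked quadruple we use
$$\Big|\int_{I_k}\chi(\omega)e^{-i\omega t}\,d\omega\Big|\le C\min(\Omega,|t|^{-1}).$$
Part 1 of Lemma 3.1, applied to the pair $(\gamma_1,\gamma_2)$, shows that the bounded random variable $\ell_{\gamma_1}-\ell_{\gamma_2}$ has density at most $C/(a\rho)$. Therefore
$$\mathbb E_k\min\big(\Omega,|\ell_{\gamma_1}-\ell_{\gamma_2}|^{-1}\big)\le C(a\rho)^{-1}\log\Omega=\Omega^{1/2+o(1)}.$$
We bound the integral associated with $(\gamma_3,\gamma_4)$ by $\Omega$. Lemma 2.2 with $p=4$ then gives
$$\mathbb E_k|Y|^2\le e^{2\bar hT}\Omega^{3/2+o(1)}.$$
So, almost surely, $|Y|\le\Omega^{9/10}e^{hT}$ for large $k$. With (3.4) this gives
$$\int_{I_k}\chi|S|^2\,d\omega\ge\tfrac12c_\theta\,\Omega Te^{hT}.$$
Since $\int\chi=\Omega$, (3.2) follows. ∎

### 3.3. Matrix elements of the resolvent

Fix an orthonormal basis of eigenforms of $\Delta$ in each degree. Let $\mathcal B_k^q$ consist of those of degree $q$ with eigenvalue at most $\Omega^4$. The Weyl law and Sobolev embedding give
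$$\#\mathcal B_k^q=O(\Omega^{4n}),\qquad\|e\|_{C^N}\le C_N\Omega^{2n+2N}\quad(e\in\mathcal B_k^q).\tag{3.5}$$

**Proposition 3.3.** *There is $C_2$ such that almost surely the following holds. For all integers $K\ge1$ and $A\ge C_0+2$, and all sufficiently large $k$,*
$$|\langle R(A+i\omega)^{N+1}e,e'\rangle|\le\Omega^{C_2}(A-\beta_q)^{-N}\tag{3.6}$$
*for all $q$, all $e,e'\in\mathcal B_k^q$, all $\omega\in I_k\cap\mathbb Z$, and all $0\le N\le Kk^2$.*

*Proof.* We first treat one time interval. Let $\chi$ be deterministic and supported in $(T-1,T+1)$, with $\chi$ and each of its derivatives at most $\Omega^{o(1)}$. Apply (2.6) with
$$u=\Omega^{-2n}e,\qquad v=\Omega^{-2n}*\overline{e'}.$$
For fixed $x,y$, expand
$$\mathbb E_k\Big|\sum_c\chi(\ell_c)e^{-i\omega\ell_c}J_c\Big|^2$$
as a sum over pairs of arcs. By (2.7) and Lemma 2.2, the linked pairs contribute at most $e^{2\bar\beta_qT}\Omega^{C_1+o(1)}$.

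For an unlinked pair take the variable supplied by Lemma 3.1. One of the two amplitudes is independent of it. In the other, each derivative falling on $u$ or $v$ costs $O(\Omega^2)$, by (3.5). It is accompanied by a $\partial$-derivative of $\Phi_\pm$, which is $O(\Omega^{-2})$. The remaining factors are controlled by Lemma 2.1. Thus part 3 of Lemma 3.1 applies, and the unlinked pairs contribute $O(\Omega^{-\infty})$.

Minkowski's inequality in $(x,y)$ now gives
$$\Big(\mathbb E_k\Big|\int\chi(t)e^{-i\omega t}\langle U_te,e'\rangle\,dt\Big|^2\Big)^{1/2}\le\Omega^{C_3}e^{\bar\beta_qT}.\tag{3.7}$$
This holds for large $k$ and $3\le T\le K'k^2$, for any fixed $K'$. The exponent $C_3$ does not depend on $K'$.

Next write
$$R(A+i\omega)^{N+1}=\int_0^\infty w(t)e^{-i\omega t}U_t\,dt,\qquad w(t)=\frac{t^N}{N!}e^{-At},$$
and insert the partition of unity $\psi(t-T)$. Choose an integer $K'\ge K\log A$.

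The terms with $T\le2$ contribute $O(\int w)=O(A^{-N})$. Those with $T>K'k^2$ contribute at most
$$C\int_{K'k^2}^\infty w(t)e^{C_0t}\,dt\le Ce^{-K'k^2}(A-C_0-1)^{-N-1}\le CA^{-N}.$$

For the other terms apply (3.7) to $\chi(t)=\psi(t-T)w(t)/w(T+1)$. This is allowed, because on the support of $\chi$,
$$|w^{(j)}(t)|\le(N+A)^je^{2A}w(T+1).$$
Moreover $w(T+1)\le e^Aw(t)$ for $t\in[T+1,T+2]$. Hence
$$\sum_{T\ge3}w(T+1)e^{\bar\beta_qT}\le e^A\int_0^\infty w(t)e^{\bar\beta_qt}\,dt=e^A(A-\bar\beta_q)^{-N-1}.$$

Since $(A-\bar\beta_q)^N\sim(A-\beta_q)^N$, the random variable
$$(A-\beta_q)^N\langle R(A+i\omega)^{N+1}e,e'\rangle$$
has second moment $O(\Omega^{2C_3})$. There are $O(\Omega^{8n+2})$ choices of $(q,e,e',\omega,N)$. Chebyshev's inequality and the Borel–Cantelli lemma give (3.6) with $C_2=C_3+4n+2$. ∎

## 4. Proof of the main theorem

Fix $\theta$ for which the conclusions of Propositions 3.2 and 3.3 hold. The rest of the argument is deterministic, and constants may now depend on $\theta$.

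### 4.1. Resonance-free regions

**Proposition 4.1.** *For every $\varepsilon>0$ there are finitely many resonances in degree $q$ with $\operatorname{Re}s\ge\beta_q+2\varepsilon$.*

*Proof.* We may assume $\varepsilon<1/2$. We work on $q$-forms. Choose an integer $A\ge C_0+2+1/\varepsilon$ so large that (2.2) gives the resolvent on $\mathcal H$ for $\operatorname{Re}s>A-1$. For $\omega\in I_k\cap\mathbb Z$ put
$$s_0=A+i\omega,\qquad R_0=R(s_0),\qquad\lambda=A-\beta_q,\qquad\hbar=\Omega^{-2},\qquad W=W_\hbar.$$

Let $\Pi$ be the orthogonal projection onto the span of $\mathcal B_k^q$. Since $W$ is microlocalized in $|\xi|<\delta<1$, the operators $(I-\Pi)W$ and $W(I-\Pi)$ are $O(\Omega^{-\infty})$ between any two Sobolev spaces. The powers of $R_0$ are uniformly bounded on $L^2$, and $\lambda^{Kk^2}=\Omega^{O(1)}$. Thus (2.9), (3.5), (3.6) and part 1 of Proposition 2.3 give, for large $k$,
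$$\|WR_0^{N+1}W\|_\hbar\le\Omega^{C_4}\lambda^{-N},\qquad0\le N\le Kk^2.\tag{4.1}$$
Here $C_4$ depends only on $C_2$, $n$ and $r$.

By (2.8), $R_\hbar$ is holomorphic and bounded on the disc $|s-s_0|\le A$. Cauchy's inequalities give
$$R_\hbar(s_0-z)=\sum_{j\ge0}z^jB_j,\qquad\|B_j\|_\hbar\le CA^{-j}\le C\lambda^{-j}.$$
For small $z$ we also have $R(s_0-z)=\sum_Nz^NR_0^{N+1}$. Comparing Taylor coefficients in the resolvent identity (1.3), we find
$$R_0^{N+1}=B_N+\sum_{i+l=N}B_iWB_l+\sum_{i+j+l=N}B_i\,WR_0^{j+1}W\,B_l.$$
For $N=Kk^2$ and large $k$, (4.1) therefore yields
$$\|R_0^{N+1}\|_\hbar\le\Omega^{C_5}\lambda^{-N-1},$$
with $C_5$ independent of $K$.

Since $\Omega=4^{k^2}$, the spectral radius of $R_0$ is at most $4^{C_5/K}\lambda^{-1}$. Choose $K$ such that $4^{-C_5/K}\lambda>\lambda-\varepsilon$. Then the Taylor series of $R$ converges on $|s-s_0|\le\lambda-\varepsilon$, and this disc contains no resonances.

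This holds for all integers $\omega$ of large modulus. Because $\lambda\varepsilon\ge1$, the disc contains the rectangle
$$\beta_q+2\varepsilon\le\operatorname{Re}s\le A,\qquad|\operatorname{Im}s-\omega|\le\tfrac12.$$
The resonances with $\operatorname{Re}s\ge\beta_q+2\varepsilon$ thus lie in a compact set. ∎

Part 1 of the theorem follows. By (2.5), we also obtain:
$$\zeta\text{ has finitely many poles in }\operatorname{Re}s>\sigma\text{ whenever }\sigma>h/2-\kappa.\tag{4.2}$$

### 4.2. Zeros near the critical line

The following observation will be used twice. Suppose that $\sigma>0$, that $\zeta$ has finitely many zeros and poles in a half-plane $\operatorname{Re}s>\sigma_0$ with $\sigma_0<\sigma$, and that it has none on $\operatorname{Re}s=\sigma$. On $(0,\infty)$ define the real measure
$$\nu=\sum_\gamma\ell_\gamma^\sharp\,\delta_{\ell_\gamma}-p(t)\,dt,\qquad p(t)=\sum_{\operatorname{Re}s>\sigma}m(s)e^{st}.$$
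Put $\nu_T=\psi(t-T)\nu$ for $T\ge3$.

By (2.3) and Proposition 2.4, the Laplace transform of $\nu$ is holomorphic and polynomially bounded in $\operatorname{Re}s\ge\sigma$. Apply Laplace inversion to $\psi(t-T)e^{-i\omega t}$, and move the contour to $\operatorname{Re}s=\sigma$. On that line the transform of this test function is $O(e^{\sigma T}\langle\operatorname{Im}s-\omega\rangle^{-\infty})$. Hence
$$|\widehat{\nu_T}(\omega)|\le C\langle\omega\rangle^{C_6}e^{\sigma T}.\tag{4.3}$$
All the exponents in $p$ have real part at most $h$, so
$$S(\omega,T)-\widehat{\nu_T}(\omega)=O(e^{hT}\langle\omega\rangle^{-\infty}).\tag{4.4}$$

Suppose now that part 2 of the theorem fails. By (4.2), the observation applies with some $\sigma<h/2$. For $T=Kk^2$, the estimates (3.2), (4.3) and (4.4) give
$$e^{hKk^2/2}\le C\,4^{C_6k^2}e^{\sigma Kk^2}+O(\Omega^{-\infty}).$$
This is false for large $k$ if $K(h/2-\sigma)>C_6\log4$. Part 2 follows.

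### 4.3. Counting closed geodesics

Take $\sigma>h/2$ with no zeros or poles on $\operatorname{Re}s=\sigma$. By part 1, the estimates (4.3) and (4.4) hold. We claim that for small $\varepsilon>0$ and integers $T\to\infty$,
$$\int_{|\omega|\le e^{hT}}|\widehat{\nu_T}(\omega)|\frac{d\omega}{\langle\omega\rangle}=O(e^{(\sigma+C_7\varepsilon)T}),\tag{4.5}$$
with $C_7$ independent of $\varepsilon$.

For $|\omega|\le e^{\varepsilon T}$ use (4.3). The remaining frequencies are covered by the $O(\sqrt T)$ sets $I_k$ that meet them. For each such $k$ we have $T\le2k^2/\varepsilon$ and $\Omega\le e^{2hT}$. On these sets use (4.4) and (3.1) with $K\ge2/\varepsilon$. This proves (4.5).

Let $I\subset[T-1,T+1]$ be an interval. The Beurling–Selberg construction [Va] gives functions $\phi_-\le\mathbf 1_I\le\phi_+$ with
$$\operatorname{supp}\widehat{\phi_\pm}\subset[-e^{hT},e^{hT}],\qquad\|\phi_\pm-\mathbf 1_I\|_{L^1}=O(e^{-hT}).$$
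In particular, $|\widehat{\phi_\pm}(\omega)|\le C/\langle\omega\rangle$. The measure $\nu_T$ is a positive measure minus a density of size $O(e^{hT})$. Therefore
$$\int\phi_-\,d\nu_T-C\le\nu_T(I)\le\int\phi_+\,d\nu_T+C.$$
By (4.5), $\nu_T(I)=O(e^{(\sigma+C_7\varepsilon)T})$ uniformly in $I$. Summing over the partition of unity, we obtain, now for real $T$,
$$\sum_{\ell_\gamma\le T}\ell_\gamma^\sharp=\int_0^Tp(t)\,dt+O(e^{(\sigma+C_7\varepsilon)T}).$$

The nonprimitive geodesics contribute $O(e^{(h/2+\varepsilon)T})$. Partial summation gives
$$\pi(T)=\int_1^Tp(t)\frac{dt}t+O(e^{(\sigma+C_7\varepsilon)T}).$$
To obtain (1.1) for a given exponent, apply this with a slightly smaller $\sigma$ and with $\varepsilon$ small. The finitely many additional terms are absorbed in the remainder. This completes the proof of the theorem. ∎

## Appendix A. Estimates on geodesics

All geometric constants below are uniform, because the family (1.2) is compact in $C^\infty$.

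*Proof of Lemma 2.1.* Use Fermi coordinates $(t,w)\in\mathbb R\times\mathbb R^{n-1}$ along the complete lift of $\bar c$. On $|w|\le1$, all derivatives of the coefficients of $\bar g$ are bounded.

A graph $w=w(t)$ is an unparametrized geodesic of $e^{2f}\bar g$ exactly when it solves a second order equation
$$w''=F\big(t,w,w',df(t,w)\big).$$
The derivatives of $F$ are bounded, uniformly in $t$, when its other arguments are small.

For a closed geodesic we impose $w(t+\bar\ell_c)=Ow(t)$, where the orthogonal matrix $O$ is given by the holonomy. For an arc with endpoints $(t_\pm,w_\pm)$ we impose $w(t_\pm)=w_\pm$, and identify $[t_-,t_+]$ affinely with $[0,\bar\ell_c]$.

The linearization at $\bar c$ is the Jacobi operator
$$w\mapsto w''-\mathsf K(t)w,\qquad\mathsf K\ge\kappa^2.$$
Suppose that $w''-\mathsf Kw=v$. At an interior maximum of $|w|^2$,
$$0\ge\tfrac12(|w|^2)''\ge\kappa^2|w|^2-|v||w|.$$
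Thus $\|w\|_\infty\le\max(\kappa^{-2}\|v\|_\infty,|w_-|,|w_+|)$, with no boundary terms in the closed case. Since $\bar\ell_c\ge1$, the equation also bounds $\|w\|_{C^2}$. The linearized boundary value problem has index zero, so it is invertible, with a bound independent of $\bar\ell_c$.

We apply the implicit function theorem. For each $N$ there is $N'$ such that the solution $w\in C^2$ is a $C^N$ function of $f\in C^{N'}(M)$ and of the endpoints. The size of the neighbourhood on which it is defined, and the bounds on its derivatives, do not depend on $c$. By uniqueness, its graph is the geodesic in the class $c$.

In our situation both $f=a\sum_j\theta_{kj}b_{kj}$ and $\partial f=ab_{kj}$ are $O(a\rho^{-N'})$ in $C^{N'}$. This proves part 1 and the bounds on $\Phi_\pm$ and $d_{x,y}\Phi_\pm$. The length is an integral over an interval of length $O(T)$, which gives the bounds in part 2. The first variation formula gives the expression for $\partial\ell_c$. It also expresses $d_{x,y}\ell_c$ through $\Phi_\pm$ and the metric at the endpoints.

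Finally, a normal Jacobi field with $J(0)=0$ satisfies $|J(\ell)|\ge\kappa^{-1}\sinh(\kappa\ell)|J'(0)|$. This bounds $d_y\Phi_-$. Reversing the arc bounds $d_x\Phi_+$. ∎

*Proof of Lemma 2.2.* We use the metric $\bar g$ throughout and omit the bars. Fix $\iota>0$ much smaller than $1$ and than the injectivity radius.

Let $E$ be a given union of at most four geodesic arcs, possibly empty, of total length $O(k^2)$. We will show that, for classes of either kind, at most $e^{phT/2}\Omega^{o(1)}$ tuples satisfy
$$c_i\ \text{ lies within }C\rho\text{ of }\ E\cup\bigcup_{l\ne i}c_l,\qquad1\le i\le p.\tag{A.1}$$

*Step 1: closeness in $M$ implies closeness in $X$.* Cut the union in (A.1) into $O(k^2)$ segments of length at most $\iota$. Given $t$, take a subarc of $c_i$ of length $\iota$ containing $c_i(t)$. A subset of this subarc of measure at least $1/(Ck^2)$ lies within $C\rho$ of a single segment. Choose two points of this subset at distance at least $1/(Ck^2)$ from each other.

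The direction of the short geodesic from $x'$ to $y'$ has derivative $O(1/d(x',y'))$ with respect to its endpoints. Hence $\dot c_i(t)$ is within $Ck^2\rho$ of a unit tangent vector, of either orientation, to one of the geodesics in the union. Here each arc of the union is prolonged by $1$ at both ends. We call that geodesic a *partner* at time $t$.

*Step 2: blocks.* Let $\tau=\varepsilon_0k$, with $\varepsilon_0>0$ small and fixed. The flow has Lipschitz constant at most $Ce^{C\tau}$ up to time $\tau$. For large $k$, the segment $c_i([t,t+\tau])$ therefore stays within $\iota$ of the continuation of its partner.

Divide each $c_i$ into
$$N=\lceil(T+2)/\tau\rceil=O(k)$$
blocks of equal length, which is at most $\tau$. Fix a finite $\iota$-net in $M$, and join each division point to a nearest point of the net. The *type* of a block is the resulting homotopy class of paths between points of the net. The sequence of types determines the class of $c_i$.

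There are at most $e^{(h+o(1))\tau}$ types, since $h$ is the volume growth rate of the universal cover [Man]. This bound is uniform in the metric: for every $\varepsilon>0$, our family is covered by finitely many $(1+\varepsilon)$-bi-Lipschitz neighbourhoods.

If the partner at the start of a block is a known geodesic, the block has only $O(k^2\tau)=O(k^3)$ possible types. Indeed, it suffices to specify the two points of the net and, to precision $\iota$, the initial and final parameters along the partner.

*Step 3: counting.* Assign a partner to each of the $pN$ blocks. Consider the two orders $c_1,\dots,c_p$ and $c_p,\dots,c_1$. For every block, in at least one of these orders, its partner lies in $E$ or precedes the geodesic containing the block. So in one of the two orders this holds for at least half of all blocks.

Choose that order and that set of blocks, and reconstruct the geodesics successively. The number of possibilities is at most
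$$2\cdot2^{pN}\,(Ck^3)^{pN}\,e^{(h+o(1))\tau pN/2}=e^{phT/2+o(k^2)}=e^{phT/2}\Omega^{o(1)}.$$
Taking $E=\emptyset$ proves the lemma for closed classes.

For arcs, choose a $C^{-1}\rho e^{-C\Lambda}$-net in $X$. Its cardinality is at most a power of $\Omega$ that does not depend on $K$. Each of the four ends of a pair lies within $\rho$ of a geodesic of length $\Lambda$ starting from this net. Every linked pair therefore satisfies (A.1) for one of at most $\Omega^{C_1}$ sets $E$. ∎

## Appendix B. A polynomial bound for flat traces

*Proof of Proposition 2.4.* Fix a degree $q$ and a large $A>\max(\sigma',h)$. For large real $|\omega|$ put
$$s_0=A+i\omega,\qquad\hbar=\omega^{-2},\qquad D=\{|s-s_0|\le A\}.$$

Take $\chi\in C_c^\infty((-2,2))$ equal to $1$ near $[-1,1]$, and let $E_\eta=\chi(\eta^2\Delta)$. These finite rank operators are bounded in $\Psi^0$. As $\eta\to0$ they converge to the identity on $C^\infty$, and hence strongly on $\mathcal H$. The proof of [DZ, Lemma 2.8] uses only the boundedness and the convergence on $C^\infty$. Thus, away from resonances,
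$$F_q(s)=\lim_{\eta\to0}e^{-t_0s}\operatorname{tr}\big(E_\eta^2U_{t_0}R(s)\big).$$
From $R=R_\hbar+RW_\hbar R_\hbar$ we obtain
$$e^{-t_0s}U_{t_0}R=e^{-t_0s}U_{t_0}R_\hbar+RW_\hbar R_\hbar-\int_0^{t_0}e^{-st}U_tW_\hbar R_\hbar\,dt.\tag{B.1}$$

*The first term of (B.1).* We claim that, uniformly in $s\in D$ and $\eta\le\hbar^2$,
$$\operatorname{tr}\big((E_\eta^2-E_{2\eta}^2)U_{t_0}R_\hbar(s)\big)=O(\eta^\infty).\tag{B.2}$$
We use $\eta$ as a second semiclassical parameter. With $Z=W_\eta-W_\hbar$,
$$R_\hbar=R_\eta+R_\eta(Z+ZR_\hbar Z)R_\eta.\tag{B.3}$$
All the operators here are polynomially bounded in $\eta^{-1}$.

The cutoff $B=E_{\eta/\delta}$ is microlocalized in $|\xi|\le2\delta$. Both $Z-BZ$ and $Z-ZB$ are $O(\eta^\infty)$ between any two Sobolev spaces. For $W_\eta$ this follows from its wave front set. For $W_\hbar$ it follows from (2.9) and $\hbar^{-1}\le\eta^{-1/2}$. So we may insert $B$ on both sides of the bracket in (B.3).

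The operator $E_\eta^2-E_{2\eta}^2$ is microlocalized in the annulus $\frac12\le|\xi|\le2$. By a partition of unity and cyclicity of the trace, it suffices to show that
$$PU_{t_0}R_\hbar P'=O(\eta^\infty)$$
when $P$ and $P'$ are microlocalized near a single point $z$ of this annulus.

The map $\varphi_{t_0}$ has no fixed points, and no nonzero covector annihilating $V$ is periodic. Hence (2.8) gives $PU_{t_0}R_\eta P'=O(\eta^\infty)$.

Next, decompose $z$ into its neutral, expanding and contracting components. One of them has norm bounded below. If $\delta$ is small, a neighbourhood of $z$ therefore avoids $\{|\xi|\le2\delta\}$ either for all $t\ge0$ or for all $t\le0$. By (2.8), we have
$$BR_\eta P'=O(\eta^\infty)\qquad\text{or}\qquad PU_{t_0}R_\eta B=O(\eta^\infty),$$
respectively. This disposes of the second term of (B.3) and proves (B.2).

At $\eta=\hbar^2$, the trace $\operatorname{tr}(E_\eta^2U_{t_0}R_\hbar)$ is $O(|\omega|^C)$, by the norm bounds of Proposition 2.3. Summing (B.2) over $\eta=2^{-j}\hbar^2$ shows that the first term of (B.1) contributes a holomorphic function of size $O(|\omega|^C)$ on $D$.

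*The other terms of (B.1).* They are of trace class on $\mathcal H$, so their regularized traces converge to their traces. By (2.9), the integral term contributes a holomorphic function of size $O(|\omega|^C)$.

Put $d_q(s)=\det(I-W_\hbar R_\hbar(s))$. Since $R=R_\hbar(I-W_\hbar R_\hbar)^{-1}$ and $\partial_sR_\hbar=-R_\hbar^2$,
$$\operatorname{tr}(RW_\hbar R_\hbar)=d_q'/d_q.$$
Therefore $F_q-d_q'/d_q$ is holomorphic and $O(|\omega|^C)$ on $D$.

The inequality $|\det(I+G)|\le e^{\|G\|_{\rm tr}}$, together with (2.9) and the bound for $R(s_0)$ on $H^{-r}$, gives
$$\sup_D|d_q|\le e^{|\omega|^C},\qquad|d_q(s_0)|^{-1}=|\det(I+W_\hbar R(s_0))|\le e^{|\omega|^C}.$$
Choose $\sigma''\in(\sigma,\sigma')$. Landau's lemma on logarithmic derivatives [MV, Lemma 6.3] yields, for $|s-s_0|\le A-\sigma'$,
$$\frac{d_q'}{d_q}(s)=\sum_{\substack{d_q(z)=0\\|z-s_0|\le A-\sigma''}}\frac1{s-z}+O(|\omega|^C).$$

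Combine these formulas using (2.4). The polar terms add up to those of $\zeta'/\zeta$ in the disc $|z-s_0|\le A-\sigma''$. By hypothesis there are none when $|\omega|$ is large. This proves the bound on the segment $\operatorname{Im}s=\omega$, $\sigma'\le\operatorname{Re}s\le A$. For $\operatorname{Re}s\ge A$, the series (2.3) is bounded. ∎
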